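\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\newcommand{\Pdv}{\mathbf{P}\dv}
\allowdisplaybreaks

\begin{document}

\title[Ericksen--Leslie equations in dimension three]{Global weak solutions to the stochastic Ericksen--Leslie equations in dimension three, with the stress in divergence form}
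\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ericksen--Leslie equations, Ericksen stress, martingale solutions, convex integration}

\begin{abstract}
We show that the simplified Ericksen--Leslie system on the three-dimensional torus, with or without noise, has a global weak solution for all initial data of finite energy. The range of the unit director is not restricted, and the momentum equation holds with the Ericksen stress in divergence form and with no defect measure. Without noise, the velocity is arbitrarily close in $L^\infty_tL^2_x$ to a field that obeys the Leray--Hopf energy inequality up to an arbitrarily small error. The full velocity gradient is only shown to lie in $L^2_tL^p_x$ for some $p>1$, so the solutions need not be of Leray--Hopf type. The proof couples the Ginzburg--Landau approximation to a convex integration scheme that acts as a feedback control.
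\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the simplified Ericksen--Leslie system with random forcing on $\T=\R^3/\mathbb Z^3$:
\begin{equation}\label{SEL}
\left\{\begin{array}{l}
\rd u+(u\cdot\nabla u+\nabla P-\Delta u)\,\rd t=-\dv(\nabla d\odot\nabla d)\,\rd t+S(u)\,\rd W_1,\\
\dv u=0,\\
\rd d+u\cdot\nabla d\,\rd t=(\Delta d+|\nabla d|^2d)\,\rd t+(d\times\h)\circ\rd W_2,\\
(u,d)|_{t=0}=(u_0,d_0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$, the pressure $P$ and the director $d$, which takes values in $\mathbb S^2$. The Ericksen stress is $(\nabla d\odot\nabla d)_{ij}=\pa_id\cdot\pa_jd$. The noises are a cylindrical Wiener process $W_1$ on a separable Hilbert space $\mathfrak U$ and an independent real Brownian motion $W_2$. The physical constants are set equal to one.

The usual approximation replaces $|\nabla d|^2d$ by $-f_\ve(d)$, where
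\[
f_\ve=\nabla F_\ve,\qquad F_\ve(d)=\tfrac1{4\ve^2}(1-|d|^2)^2 .
\]
The energy law bounds $\nabla d$ only in $L^\infty_tL^2_x$, so a defect measure may appear in the stress as $\ve\to0$.

In the deterministic case ($S=0$, $\h=0$), \eqref{SEL} is a simplification of the model of Ericksen \cite{Er} and Leslie \cite{Le}, and the penalized system was solved by Lin--Liu \cite{LL}. In dimension two, global weak solutions were constructed by Lin--Lin--Wang \cite{LLW} and Hong \cite{Ho}. Kortum \cite{Ko} and Du--Huang--Wang \cite{DHW} then showed that the planar defect does not affect the limit equation. In dimension three smooth solutions can blow up \cite{HLLW}. Lin--Wang \cite{LW} obtained global Leray--Hopf solutions when $d_0$ takes values in a hemisphere, a hypothesis that is still needed in the recent work \cite{BN}. Kortum--Wang \cite{KW} treated axisymmetric data without swirl. For general data there are measure-valued and energy-variational solutions \cite{La,LR}, which allow a defect in the stress.

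The three-dimensional difficulty is not only technical. Write $\tau(d)=\Delta d+|\nabla d|^2d$. For smooth $d$, the force $\dv(\nabla d\odot\nabla d)$ equals $\tau(d)\cdot\nabla d$ up to a gradient. For singular $d$ the two can differ by point forces. This happens for $\omega(x/|x|)$ when $\omega$ is a M\"obius map other than a rotation \cite{BCL}, and the identity can be lost under weak limits of stationary harmonic maps \cite{DLL}. So a solution of the system with $\tau(d)\cdot\nabla d$ in place of the stress need not solve \eqref{SEL}.

For the stochastic problem, the penalized system was studied in \cite{BHR}, partially regular planar solutions in \cite{BHP}, and strong solutions with general Frank constants in \cite{FGHHW}. Our starting point is the paper of Du--Wang \cite{DW}, who obtained global weak martingale solutions in dimension two as Ginzburg--Landau limits. We solve their integral identities in dimension three, for arbitrary finite-energy data.

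We write $\|\cdot\|_r$ for the norm of $L^r(\T)$, $\mathbf H$ for the divergence-free fields in $L^2(\T)$, and $\mathbf P$ for the Leray projection. Matrices carry the Frobenius norm. We also set
\[
\nabla^sf=\nabla f+(\nabla f)^T,\qquad \cE(u,d)=\tfrac12\big(\|u\|_2^2+\|\nabla d\|_2^2\big),\qquad \cE_0=\cE(u_0,d_0).
\]

\begin{definition}\label{def}
A global weak martingale solution of \eqref{SEL} consists of a filtered probability space, Wiener processes $W_1,W_2$ as above for this filtration, and an adapted process $(u,d)$ with weakly continuous paths in $\mathbf H\times H^1(\T,\mathbb S^2)$, such that the following hold.
\begin{enumerate}
\item For every $T<\infty$,
\[
\E\Big[\sup_{t\le T}\cE(u,d)+\int_0^T\|\tau(d)\|_2^2\,\rd t\Big]<\infty .
\]
\item For all smooth $\varphi,\psi:\T\to\R^3$ with $\dv\varphi=0$, almost surely, for all $t\geq0$,
\begin{align}
\int(u(t)-u_0)\cdot\varphi&=\int_0^t\!\!\int\big[(u\otimes u+\nabla d\odot\nabla d):\nabla\varphi+u\cdot\Delta\varphi\big]\label{wu}\\
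&\quad+\int_0^t\langle\varphi,S(u)\,\rd W_1\rangle,\nonumber\\
\int(d(t)-d_0)\cdot\psi&=\int_0^t\!\!\int\big[d\cdot(u\cdot\nabla\psi)+d\cdot\Delta\psi+|\nabla d|^2d\cdot\psi\big]\label{wd}\\
&\quad+\int_0^t\!\!\int(d\times\h)\cdot\psi\,\rd x\circ\rd W_2 .\nonumber
\end{align}
\end{enumerate}
The Stratonovich integral is understood through its It\^o form. A deterministic solution with $S=0$ and $\h=0$ is called a global weak solution.
\end{definition}

\begin{assumption}\label{ass}
$(u_0,d_0)\in\mathbf H\times H^1(\T,\mathbb S^2)$ and $\h\in C^2(\T,\R^3)$. The map $S$ sends $\mathbf H$ to the Hilbert--Schmidt operators from $\mathfrak U$ to $\mathbf H\cap H^2$, and for some $q\in[1,2)$,
\[
\|S(u)-S(u')\|_{\mathcal L_2(\mathfrak U,H^2)}\le C\|u-u'\|_q .
\]
\end{assumption}

Additive noise and $S=0$ are included. Throughout the paper, $p=51/50$.

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold and let $\eta\in(0,1)$. Then \eqref{SEL} has a global weak martingale solution. Its velocity has the form $u=\bar v+w$, where $\E\int_0^T\|\nabla\bar v\|_2^2\,\rd t<\infty$ for every $T$ and, almost surely,
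\begin{equation}\label{wsmall}
\int_0^\infty\|\nabla w\|_p^2\,\rd t+\big|\{(x,t):w(x,t)\ne0\}\big|\le\eta .
\end{equation}
\end{theorem}

\begin{theorem}\label{det}
Let $S=0$, $\h=0$, $(u_0,d_0)\in\mathbf H\times H^1(\T,\mathbb S^2)$ and $\eta\in(0,1)$. Then \eqref{SEL} has a global weak solution that attains its data strongly in $L^2\times H^1$. Moreover $u=\bar v+w$, where \eqref{wsmall} holds and, for every $t\geq0$,
\[
\|w(t)\|_2\le\eta,\qquad \cE(\bar v(t),d(t))+\int_0^t\big(\|\nabla\bar v\|_2^2+\|\tau(d)\|_2^2\big)\,\rd s\le\cE_0+\eta .
\]
\end{theorem}

In particular, every smooth solution continues past its blow-up time as a weak solution: apply Theorem \ref{det} to its weak limit at that time. To our knowledge, the existence of distributional solutions of \eqref{SEL} for general three-dimensional data is new even without noise.

We stress what is not proved. We do not show that $\nabla w\in L^2_{t,x}$, a bound which is part of the definitions in \cite{DW,LW}. The existence of Leray--Hopf solutions satisfying \eqref{wu} for general data is therefore not settled here. We work on the torus, and our hypotheses on the noise are stronger than those of \cite{DW}, where $q=2$ and $S$ takes values in $H^1$.

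The proof uses convex integration \cite{DS,BV}, which has produced solutions for prescribed data in other settings \cite{Wi,HZZ}. The usual iteration is not available here. The director equation is weakly closed, so its errors cannot be removed by oscillations. Its weak solutions are not known to be stable, so a small change of $u$ could change the stress completely. We therefore run all steps of the iteration at once, as a feedback control for the Ginzburg--Landau system.

The $j$th step watches the part of the stress where $|\nabla d|\sim2^j$ and cancels it by thin pulses of velocity. Each such part is bounded and passes to the limit. Elastic energy that concentrates moves to ever higher steps, and in the limit it disappears together with the pulses that cancel it. The pulses have very large gradients and could pump energy into the director. We prevent this by launching them one at a time, at places where there is little elastic energy.

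Several ingredients are borrowed. The pulses are short pieces of the Mikado flows of \cite{DaS}. Cancelling a stress only on time average is due to Cheskidov--Luo \cite{CL}, and a single building block at a time is used in \cite{BCK,NW}. The placement rule is the balancing argument of \cite[Chapter 2]{AS}. The regular part of the velocity is filtered as in the Bardina model \cite{CLT}. The limit in the director equation uses the cross product device of Chen \cite{Ch}. Restarting in order to discard an energy defect is familiar from \cite{BFH}.

Section \ref{s2} constructs the pulses. Section \ref{s3} defines the controlled system and derives estimates independent of $\ve$. Theorem \ref{main} is proved in Section \ref{s4} and Theorem \ref{det} in Section \ref{s5}. Appendix \ref{app} contains It\^o's formula for a weighted energy.

\section{Velocity pulses with a prescribed mean stress}\label{s2}

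This section is deterministic. For a tensor field $F$, let $z=\cS[F]$ solve
\[
\pa_tz-\Delta z=-\Pdv F,\qquad z(0)=0,
\]
and put
\[
\|z\|_*=\sup_{t\geq0}\|z(t)\|_{C^{1/2}}+\|z\|_{L^2(\R_+;L^\infty)}+\|\nabla z\|_{L^2(\R_+;L^2)}.
\]

\begin{lemma}\label{stokes}
If $F=0$ for $t\geq T$, then
\[
\|\cS[F]\|_*\le C_T\|F\|_{L^{12}(\T\times\R_+)},\qquad \|\cS[F]\|_*\le C_T\sup_t\Big\|\int_0^tF\,\rd s\Big\|_{H^4}.
\]
\end{lemma}

\begin{proof}
We have $\|e^{t\Delta}\Pdv F\|_{C^{1/2}}\le Ct^{-7/8}\|F\|_{12}$, and $t^{-7/8}\in L^{12/11}(0,T)$. Together with the energy identity this gives the first bound on $[0,T]$. After time $T$, the field $z$ is a mean-zero solution of the heat equation and decays exponentially. For the second bound put $Q=\int_0^tF$. On $[0,T]$ we have $z=-\Pdv Q+\cS[\Delta Q]$, and we apply the first bound to $\Delta Q$.
\end{proof}

Fix a smooth $\Psi$ with compact support in the unit disc of $\R^2$ and $\|\Delta\pa_1\Psi\|_{L^2}=1$. Fix $\chi\in C_c^\infty(-1,1)$ and $g\in C_c^\infty(0,1)$ with $\int\chi^2=\int g^2=1$. For $0<L<1/10$ and $x=(x',x_3)$ set
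\[
\rho=L^{11},\qquad \Phi(x)=\rho^3(\rho^2L)^{-1/2}\Psi(x'/\rho)\chi(x_3/L),\qquad Y=(-\pa_3\Phi,0,\pa_1\Phi).
\]
A \emph{placement} is a pair $\lambda=(y,O)\in\T\times SO(3)$, and $\rd\lambda$ is the Haar probability measure. Write $\xi=Oe_3$, and let $\ell_\lambda$ be the segment $y+[-L,L]\xi$. Regard $Y_\lambda(x)=OY(O^T(x-y))$ as a field on $\T$, and define
\begin{gather*}
U_\lambda=\Delta Y_\lambda,\qquad G_\lambda=\nabla^sY_\lambda,\qquad \phi_\lambda(x)=\exp\big(-\operatorname{dist}(x,\ell_\lambda)/\rho\big),\\
\Sigma_\lambda=e^{L^4\Delta}(U_\lambda\otimes U_\lambda),\qquad H_\lambda=-\int_0^{L^4}e^{s\Delta}\nabla^s(U_\lambda\cdot\nabla U_\lambda)\,\rd s .
\end{gather*}
Note that $|\nabla\phi_\lambda|\le\phi_\lambda/\rho$, and that the integral of $\phi_\lambda(x)$ in $x$, or in $y$, is at most $C\rho^2L$.

\begin{lemma}\label{block}
The field $U_\lambda=\dv G_\lambda$ is divergence free. Both $U_\lambda$ and $G_\lambda$ are supported within distance $\rho$ of $\ell_\lambda$. With absolute constants,
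\begin{gather}
\rho^{-1}|G_\lambda|+|U_\lambda|+\rho|\nabla U_\lambda|\le C(\rho^2L)^{-1/2},\qquad \Big|\int U_\lambda\otimes U_\lambda-\xi\otimes\xi\Big|\le CL,\label{b1}\\
\Pdv(U_\lambda\otimes U_\lambda)=\Pdv(\Sigma_\lambda+H_\lambda),\qquad\|H_\lambda\|_1\le CL,\qquad\|\Sigma_\lambda\|_{H^4}\le CL^{-11}.\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
Take $\lambda=(0,I)$. The first assertions follow from $\dv Y=0$. We have
\[
U=(\rho^2L)^{-1/2}\big[(\Delta\pa_1\Psi)(x'/\rho)\chi(x_3/L)e_3+O(\rho/L)\big].
\]
Each derivative in $x'$ costs a factor $1/\rho$, and each derivative in $x_3$ a factor $1/L$. This gives \eqref{b1}. It also shows that $f=U_1\pa_1U+U_3\pa_3U=U\cdot\nabla U$ satisfies $\|f\|_1\le C/L$. Hence
\[
\|H\|_1\le C\|f\|_1\int_0^{L^4}s^{-1/2}\,\rd s\le CL .
\]
Since $\Pdv\nabla^sf=\mathbf P\Delta f$, we get $\Pdv H=\mathbf P(f-e^{L^4\Delta}f)$, which is the identity in \eqref{b2}. Finally, $e^{s\Delta}$ maps $L^1$ to $H^4$ with norm at most $Cs^{-11/4}$ for $s\le1$.
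\end{proof}

We now arrange these blocks in time. Fix $K,T,\Lambda\geq1$, $\alpha\in(0,1)$, and a number $t_*$ that is an integer power of $2$. Let $\delta$ be the power of $2$ with
\begin{equation}\label{delta}
\tfrac12\Lambda\rho^2L^{1/2}<\delta\le\Lambda\rho^2L^{1/2},
\end{equation}
and take $L$ so small that $\delta\le\min(t_*,1)$. The \emph{inputs} are:
\begin{itemize}
\item a time $\theta\le T$, and a bounded function $m(t)\geq1$ with $m=1$ on $[0,\theta]$;
\item a symmetric tensor field $A$ that vanishes for $t\notin[t_*,\theta]$, with $\|A(t)\|_{C^{1/2}}\le K$;
\item a density $\mu(x,t)\geq0$ with $\|\mu(t)\|_1\le K$ for $t\le\theta$.
\end{itemize}
The \emph{launch times} are the points $n\delta\in[t_*,\theta)$ with $n\in\mathbb N$. For each of them let $\vartheta_n\le(n+1)\delta$ be defined by $\int_{n\delta}^{\vartheta_n}m\,\rd t=\delta$.

\begin{proposition}\label{gen}
There are placements $\lambda_n$, a divergence-free field $w$ and symmetric tensor fields $Z,E$ with
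\begin{equation}\label{weq}
\pa_tw-\Delta w+\Pdv(w\otimes w)=\Pdv(Z+E).
\end{equation}
The fields $w,Z,E$ vanish outside the intervals $(n\delta,\vartheta_n)$. On such an interval they depend measurably on $m$ up to the current time and on $A,\mu$ up to time $n\delta$. The following estimates hold, with $C_0$ absolute and $C=C(K,T,\Lambda,\alpha)$:
\begin{align}
&\|E(t)\|_1\le\big(C_0K^{1/2}\Lambda^{-1}+CL^{1/2}\big)m(t),\label{g1}\\
&\|w(t)\|_2^2\le C_0\Big(\alpha+\sup_{t-2\delta\le s\le t}\|A(s)\|_1\Big),\label{g2}\\
&\rho^{-1}|w|+|\nabla w|\le C\delta^{-1}\phi_{\lambda_n}\quad\text{on }(n\delta,\vartheta_n),\label{g3}\\
&\sum_n\int\phi_{\lambda_n}\,\mu(n\delta)\,\rd x\le CL^{1/2}.\label{g4}
\end{align}
As $L\to0$, uniformly in the inputs,
\begin{equation}\label{g5}
\|\cS[A+Z]\|_*+\sup_t\big(\|w(t)\|_q+\|\nabla w(t)\|_p+|\{w(t)\ne0\}|\big)\to0 .
\end{equation}
Finally, $\|w\|_{C^1}+\|Z\|_\infty\le C_L$ and $\|\pa_tw\|_\infty+\|E\|_{C^1}\le C_Lm(t)$, where $C_L$ depends also on $L$.
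\end{proposition}

\begin{proof}
For each launch time put
\[
\bar A_n=\frac1\delta\int_{(n-1)\delta}^{n\delta}A\,\rd t,\qquad a_n(\lambda)=\alpha+\tfrac{15}2\big(|\bar A_n(y)|-\xi\cdot\bar A_n(y)\xi\big),
\]
and
\[
M_n=\int a_n\,\rd\lambda,\qquad \bar Z_n=\int a_n\Sigma_\lambda\,\rd\lambda .
\]
Then $\alpha\le a_n\le16K$ and $\alpha\le M_n\le\alpha+15\|\bar A_n\|_1$.

For a symmetric matrix $B$, the mean of $(\xi\cdot B\xi)\,\xi\otimes\xi$ over the sphere is $\frac1{15}(2B+(\operatorname{tr}B)I)$. Hence
\[
\int a_n(x,O)\,\xi\otimes\xi\,\rd O=\pi_n(x)I-\bar A_n(x)
\]
for a scalar function $\pi_n$. The function $a_n$ is bounded in $C^{1/2}$ with respect to $y$, and $U_\lambda$ is supported where $|x-y|\le2L$. By \eqref{b1},
\begin{equation}\label{mean}
\big\|\bar Z_n+e^{L^4\Delta}(\bar A_n-\pi_nI)\big\|_\infty\le CL^{1/2}.
\end{equation}

\emph{Choice of the placements.} Set $Q_n=0$ at the first launch time. Given $Q_n$, let $\lambda_n$ be a measurably chosen minimizer of the continuous function
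\begin{equation}\label{greedy}
\lambda\mapsto\|Q_n+\delta(M_n\Sigma_\lambda-\bar Z_n)\|_{H^4}^2+\int\phi_\lambda\,\mu(n\delta)\,\rd x ,
\end{equation}
and put $Q_{n+1}=Q_n+\delta(M_n\Sigma_{\lambda_n}-\bar Z_n)$. Under the probability measure $M_n^{-1}a_n\,\rd\lambda$, the field $M_n\Sigma_\lambda-\bar Z_n$ has mean zero. So the mean of \eqref{greedy}, and hence its minimum, is at most
\[
\|Q_n\|_{H^4}^2+C\delta^2L^{-22}+C\rho^2L .
\]
There are at most $T/\delta$ launch times. Summing and using \eqref{delta}, we find
\begin{equation}\label{disc}
\|Q_{n+1}\|_{H^4}^2+\sum_{l\le n}\int\phi_{\lambda_l}\,\mu(l\delta)\,\rd x\le C\big(\delta L^{-22}+\delta^{-1}\rho^2L\big)\le CL^{1/2}.
\end{equation}
This proves \eqref{g4}.

\emph{The pulses.} On $(n\delta,\vartheta_n)$ let $g_n(t)=g\big(\delta^{-1}\int_{n\delta}^tm\big)$, and define
\begin{gather*}
w=M_n^{1/2}g_nU_{\lambda_n},\qquad Z=M_ng_n^2\Sigma_{\lambda_n},\\
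E=M_n^{1/2}g_n'G_{\lambda_n}-\nabla^sw+M_ng_n^2H_{\lambda_n}.
\end{gather*}
Lemma \ref{block} gives \eqref{weq}, \eqref{g2}, \eqref{g3} and the last sentence of the proposition. It also gives
\[
\|G_\lambda\|_1\le C_0\rho^2L^{1/2}\le2C_0\delta/\Lambda,\qquad\|\nabla U_\lambda\|_1\le C_0L^{1/2},
\]
which together with \eqref{b2} yield \eqref{g1}. The support of $w(t)$ has measure at most $C\rho^2L$. Also $\|w\|_q\le C(\rho^2L)^{1/q-1/2}$ and $\|\nabla w\|_p\le CL^{23/p-45/2}$. Both exponents are positive, so the terms of \eqref{g5} containing $w$ tend to zero.

\emph{The Stokes term.} Let $\bar A=\bar A_n$ and $\bar Z=\bar Z_n$ on $[n\delta,(n+1)\delta)$ when $n\delta$ is a launch time, and let both vanish at other times. Then
\[
A+Z=(A-e^{L^4\Delta}A)+(e^{L^4\Delta}\bar A+\bar Z)+e^{L^4\Delta}(A-\bar A)+(Z-\bar Z).
\]
The first term is $O(L)$ in $L^\infty$. By \eqref{mean}, the second is $O(L^{1/2})$ in $L^\infty$ up to a scalar multiple of $I$, which $\Pdv$ annihilates.

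For the third term, telescoping gives $\|\int_0^t(A-\bar A)\|_1\le3K\delta$. So its time integral is $O(\delta L^{-11})$ in $H^4$. For the fourth, note that $\int g_n^2\,\rd t=\delta$ for every pulse except possibly the last. Its time integral therefore differs from some $Q_n$ by $O(\delta L^{-11})$ in $H^4$, and is $O(L^{1/4})$ by \eqref{disc}. Lemma \ref{stokes} now gives $\|\cS[A+Z]\|_*\le CL^{1/4}$.
\end{proof}

\section{Uniform estimates on the approximate solutions}\label{s3}

Fix a stochastic basis carrying $W_1$ and $W_2$, and fix an integer $k\geq1$. Put
\[
\ve=2^{-k},\qquad \sigma(t)=\min(t,1)^3+\ve^3,\qquad J=(1-\sigma(t)\Delta)^{-1}.
\]
We consider the system
\begin{equation}\label{GL}
\left\{\begin{array}{l}
\rd V=(\Delta V-J\Pdv\Pi)\,\rd t+J^{-1}S(\hat u)\,\rd W_1,\\
\rd d=(\tau_\ve-\hat u\cdot\nabla d)\,\rd t+(d\times\h)\circ\rd W_2,\\
(V,d)|_{t=0}=(u_0,d_0),
\end{array}\right.
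\end{equation}
in which
\begin{gather*}
v=JV,\qquad\Pi=v\otimes v+\nabla d\odot\nabla d,\qquad\tau_\ve=\Delta d-f_\ve(d),\\
\hat u(t)=v(t)+\sum_{j=1}^k\big(w_j(t)+z_j(t-\delta_k)\big).
\end{gather*}
The pair $(w_j,z_j)$, called \emph{generation} $j$, and the small delay $\delta_k$ are defined below. The fields $z_j$ are zero at negative times.

Let $e_\ve=\frac12|\nabla d|^2+F_\ve(d)$ and
\[
\cQ(t)=\tfrac12\|V(t)\|_2^2+\int e_\ve(t)\,\rd x+\int_0^t\big(\|\nabla V\|_2^2+\|\tau_\ve\|_2^2\big)\,\rd s .
\]
For $j\geq0$ set
\[
N_j=2^j(2\cE_0+3),\qquad\theta_j=\inf\{t:\cQ(t)+t\geq N_j\}\le N_j .
\]
We solve \eqref{GL} only on $[0,\theta_k]$. Put $N(t)=N_0$ on $[0,\theta_0]$, $N(t)=N_j$ on $(\theta_{j-1},\theta_j]$, and $N(t)=N_k$ after $\theta_k$. Thus $\cQ\le N$.

We record three consequences of \eqref{GL}. First, $|d|\le1$ by Appendix \ref{app}.

Second, since $\pa_tJ=\sigma'\Delta J^2$,
\begin{equation}\label{veq}
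\rd v+\big(\Pdv(v\otimes v)-\Delta v\big)\rd t=\Pdv R\,\rd t+S(\hat u)\,\rd W_1,
\end{equation}
where $R=v\otimes v-J^2\Pi+\sigma'\nabla^sJv$. The operator $J$ is a contraction on $L^1$ and on $L^2$, and $J^2$ has a Lipschitz kernel. Hence
\begin{gather}
\|\sigma'\nabla^sJv\|_2\le C\min(t,1)^{1/2}\|V\|_2,\qquad\|R\|_1\le CN,\label{R1}\\
\|v\|_{C^{1/2}}^2+\|R\|_{C^{1/2}}\le C(j)N\quad\text{for }t\geq2^{-j}.\label{R2}
\end{gather}

Third, multiplying the definition of $\tau_\ve$ by $d$ and integrating gives
\[
\int\ve^{-2}(1-|d|^2)|d|^2=\|\nabla d\|_2^2+\int\tau_\ve\cdot d .
\]
Since $|f_\ve(d)|\le\ve^{-2}(1-|d|^2)|d|^2+4F_\ve(d)$, it follows that $\|\Delta d\|_1\le4\int e_\ve+2\|\tau_\ve\|_2$. Therefore
\begin{equation}\label{L1}
\|\nabla d-\nabla e^{s\Delta}d\|_1\le Cs^{1/2}\Big(\int e_\ve\,\rd x+\|\tau_\ve\|_2\Big).
\end{equation}

\subsection*{The feedback}
Fix a smooth $\beta:\R\to[0,1]$ with $\beta=1$ on $[0,1]$ and $\beta=0$ on $[2,\infty)$. For a matrix $F$ put $\Theta_j(F)=\beta(2^{-j}|F|)\,F\odot F$. Then
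\begin{equation}\label{Theta}
|\Theta_j(F)|\le4^{j+1},\qquad|\Theta_j(F)-\Theta_j(F')|\le C\min(2^j,|F|+|F'|)\,|F-F'| .
\end{equation}
Let $\cI_0=\emptyset$ and $\cI_j=[2^{-j},\theta_j]$ for $j\geq1$. These intervals increase with $j$.

We define the generations by induction, starting from $u^{(0)}=v$, $D_0=0$ and $\cT_0=0$. For $j\geq1$ set
\[
\cT_j[F]=1_{\cI_j}(t)\big(R+D_{j-1}+\Theta_j(F)\big),\qquad d_j=e^{s_j\Delta}d,
\]
and
\[
A_j=(\cT_j-\cT_{j-1})[\nabla d_j],\qquad B_j=(\cT_j-\cT_{j-1})[\nabla d]-A_j .
\]
Let $(w_j,Z_j,E_j)$ be given by Proposition \ref{gen} with
\[
A=A_j,\quad\mu=e_\ve,\quad t_*=2^{-j},\quad\theta=\theta_j,\quad T=N_j,\quad m=\max(1,N/N_j),
\]
and with parameters $K_j,\Lambda_j,\alpha_j,L_j$. Denote the associated $\rho,\delta$ by $\rho_j,\delta_j$. Finally put
\begin{gather*}
z_j=\cS[A_j+B_j+Z_j],\qquad u^{(j)}=u^{(j-1)}+w_j+z_j,\\
X_j=u^{(j)}\otimes u^{(j)}-u^{(j-1)}\otimes u^{(j-1)}-w_j\otimes w_j,\qquad D_j=D_{j-1}+E_j+X_j .
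\end{gather*}
The fields $w_j,z_j,E_j,X_j$ vanish for $t\le2^{-j}$. Adding \eqref{veq}, \eqref{weq} and the equations for the $z_j$, we obtain
\begin{equation}\label{ujeq}
\begin{split}
\rd u^{(j)}+\big(\Pdv(u^{(j)}\otimes u^{(j)})-\Delta u^{(j)}\big)\rd t
&=\Pdv\big(R+D_j-\cT_j[\nabla d]\big)\rd t\\
&\quad+S(\hat u)\,\rd W_1 .
\end{split}
\end{equation}

\subsection*{The parameters}
All parameters are deterministic and independent of $k$. Suppose that those of the generations $i<j$ are fixed, together with constants $\kappa_i$ defined in Lemma \ref{work}. We make the following choices, in this order.

(a) Take $\eta_j>0$ with $\eta_j\le4^{-j}\eta/100$ and $\eta_j\le2^{-j-1}\eta_i/\kappa_i$ for all $i<j$.

(b) By \eqref{R2} and Proposition \ref{gen}, there is $\Gamma_j\geq1$ such that, for $t\geq2^{-j}$,
\[
\sum_{i<j}\|w_i\|_\infty\le\Gamma_j,\qquad 1+\|v\|_\infty+\sum_{i<j}\|w_i\|_\infty\le\Gamma_jN^{1/2}.
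\]
Put $\alpha_j=\eta_j/(10\Gamma_j)$.

(c) By \eqref{L1} and \eqref{Theta}, $|B_j|\le C4^j$ and $\|B_j\|_{L^1_{t,x}}\le C2^jN_j^2s_j^{1/2}$. By interpolation and Lemma \ref{stokes}, we can fix $s_j\le2^{-j}$ so that $\|\cS[B_j]\|_*\le\alpha_j/2$.

(d) On $\cI_j$ we have $N\le N_j$. So \eqref{R2} and the bounds for the earlier generations give a constant $K_j\geq N_j$ with $\|A_j\|_{C^{1/2}}\le K_j$.

(e) Take $\Lambda_j$ large and then $L_j$ small. By \eqref{g1} and \eqref{g5} we can arrange that $\delta_j\le2^{-j}$, that $\delta_j\le\delta_i$ for $i<j$, that $\|E_j\|_1\le\alpha_jN$, and that
\begin{equation}\label{tiny}
\|z_j\|_*\le\alpha_j,\qquad\sup_t\|w_j\|_q+\|\nabla w_j\|_{L^2(\R_+;L^p)}+|\{w_j\ne0\}|\le\alpha_j .
\end{equation}
Further smallness conditions on $L_j$ are imposed in Lemmas \ref{work} and \ref{kin}. They involve only quantities that are fixed before $L_j$.

From (b) and (e) we get
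\begin{equation}\label{err}
\|E_j\|_1+\|X_j\|_1\le\eta_jN,\qquad2\int|w_j|\sum_{i<j}|w_i|\,\rd x\le\eta_j .
\end{equation}

The controlled system has an adapted solution on $[0,\theta_k]$. Indeed, cut the time axis at the multiples of $\delta_k$ and at $\theta_0,\dots,\theta_k$. On each of the finitely many pieces, $\hat u-v$ is bounded and is determined by the history up to the left endpoint. The nonlinear drift in \eqref{GL} is Lipschitz on bounded sets from $\mathbf H\times H^1$ to $H^{-1}\times L^2$, and the noise coefficients are Lipschitz on $\mathbf H\times H^1$. Truncation and the standard variational theory \cite{LiR} give a unique local solution in
\[
C_t(\mathbf H\times H^1)\cap L^2_t(H^1\times H^2).
\]
It continues as long as $\cQ$ is bounded.

Since $\|\hat u\|_q\le\|V\|_2+1$, the Kolmogorov criterion and \eqref{GL} give, for $l\le k$,
\begin{equation}\label{hold}
\E\Big[\|v\|_{C^{1/3}([0,\theta_l];H^{-3})}+\|d\|_{C^{1/3}([0,\theta_l];H^{-3})}\Big]\le C(l).
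\end{equation}

The next lemma is the key estimate. It says that the pulses do almost no work on the director.

\begin{lemma}\label{work}
Let $\omega_j(t)=\int(|w_j|+|\nabla w_j|)e_\ve\,\rd x$ and $\cW_j=\E\int_0^{\theta_k}\omega_j\,\rd t$. If each $L_j$ is small enough, then $\cW_j\le2\eta_j$ for all $j\le k$.
\end{lemma}

\begin{proof}
Fix $j$ and drop the index from $\rho,\delta,L$. The constants $C$ in this proof may depend on $K_j,N_j,\Lambda_j,\alpha_j$, but not on $L$ or $k$. Take $L$ so small that
\[
\delta(\rho^{-2}+\Gamma_j^2N_j)\le1 .
\]
This is possible because $\delta\rho^{-2}\le\Lambda_jL^{1/2}$.

Consider a pulse of generation $j$ launched at time $n\delta$, and put $y_n(t)=\int\phi_{\lambda_n}e_\ve(t)\,\rd x$. The weight is known at time $n\delta$. Apply \eqref{A3} with $a=\sum_{i\geq j}w_i$ and $b=\hat u-a$. By (b) and \eqref{tiny}, $|b|^2\le\Gamma_j^2N\le\Gamma_j^2N_jm$. Using \eqref{g3} for $w_j$, we obtain on $[n\delta,\vartheta_n\wedge\theta_k]$
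\[
\rd y_n\le\Big(c(t)y_n+C\rho^2L+2\rho^{-1}\sum_{i>j}\omega_i\Big)\rd t+\rd(\text{martingale}),
\]
where
\[
c(t)=C\delta^{-1}+2\rho^{-2}+2\Gamma_j^2N_jm(t).
\]
Since $\int_{n\delta}^{\vartheta_n}m=\delta$, we have $\int_{n\delta}^{\vartheta_n}c\le C$.

Multiply by $\exp(-\int_{n\delta}^tc)$ and take expectations. For $n\delta\le t\le(n+1)\delta$ this gives
\[
\E\big[1_n1_{\{t\le\vartheta_n\wedge\theta_k\}}y_n(t)\big]\le C\,\E\Big[1_n\Big(y_n(n\delta)+\rho^2L\delta+\rho^{-1}\sum_{i>j}\int_{n\delta}^{\vartheta_n\wedge\theta_k}\omega_i\,\rd s\Big)\Big],
\]
where $1_n$ indicates that $n\delta$ is a launch time. By \eqref{g3}, $\omega_j\le C\delta^{-1}y_n$ during the pulse. Integrate in $t$, sum over $n$, and use \eqref{g4}. The result is
\[
\cW_j\le CL^{1/2}+C\rho^{-1}\sum_{j<i\le k}\cW_i .
\]
Require $CL^{1/2}\le\eta_j$ and define $\kappa_j=C/\rho$. By (a), $\kappa_j\sum_{i>j}2\eta_i\le\eta_j$. The lemma follows by downward induction from $j=k$.
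\end{proof}

\begin{lemma}\label{energy}
Let $\cN_T=\sup_{t\le T\wedge\theta_k}(\cQ(t)+t)$. Then $\E\cN_T\le C_T$, with $C_T$ independent of $k$.
\end{lemma}

\begin{proof}
Put $\hat z=\sum_jz_j(\cdot-\delta_k)$. Apply It\^o's formula to $\frac12\|V\|_2^2$, and apply \eqref{A2} with $\phi=1$, $a=v+\sum_jw_j$ and $b=\hat z$. The two terms containing $\nabla v:\nabla d\odot\nabla d$ cancel, and $\int v\otimes v:\nabla v=0$. Thus
\begin{equation}\label{Qid}
\begin{split}
\cQ(t)=\cE_0&+\int_0^t\!\!\int\tau_\ve\cdot(\hat z\cdot\nabla d)-\sum_j\int_0^t\!\!\int\nabla w_j:\nabla d\odot\nabla d\\
&+\int_0^tI\,\rd s+\mathfrak m(t).
\end{split}
\end{equation}
Here $|I|\le C(1+\cQ)$, and $\mathfrak m$ is a martingale with $\rd\langle\mathfrak m\rangle\le C(1+\cQ)^2\rd t$. Both vanish if $S=0$ and $\h=0$.

By \eqref{tiny}, the first integral is at most
\[
2\|\hat z\|_{L^2(0,t;L^\infty)}\sup_{s\le t}\cQ\le\tfrac1{100}\sup_{s\le t}\cQ .
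\]
The sum is at most $2\sum_j\int_0^{\theta_k}\omega_j$, which has expectation at most $1$ by Lemma \ref{work}. The Burkholder--Davis--Gundy inequality gives
\[
\E\sup_{t\le T\wedge\theta_k}|\mathfrak m|\le\tfrac14\E(1+\cN_T)+C\int_0^T\E(1+\cN_s)\,\rd s .
\]
Gronwall's lemma finishes the proof.
\end{proof}

Note that $N(t)\le N_0+2\cN_T$ for $t\le T$. It remains to bound the kinetic energy of the pulses.

\begin{lemma}\label{kin}
If each $L_j$ is small enough, then
\[
\E\sup_{t\le T\wedge\theta_k}\sum_{j\le k}\|w_j(t)\|_2^2\le C_T,
\]
with $C_T$ independent of $k$.
\end{lemma}

\begin{proof}
For $j\geq2$ put $\Upsilon_j=(\Theta_j-\Theta_{j-1})(\nabla d_j)$. Then
\begin{equation}\label{Aj}
A_j=1_{\cI_j\setminus\cI_{j-1}}\big(R+D_{j-1}+\Theta_j(\nabla d_j)\big)+1_{\cI_{j-1}}\big(E_{j-1}+X_{j-1}+\Upsilon_j\big).
\end{equation}
By \eqref{R1} and \eqref{err}, $\|A_j(s)\|_1\le CN(s)\le CN_j$ on $\cI_j$, and this holds for $j=1$ too.

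Fix $t$. If $j=1$ or $\theta_{j-1}<t$, then $N_j\le2N(t)$. The $N_j$ grow geometrically, so by \eqref{g2} these generations contribute at most $CN(t)$ in total.

Now let $j\geq2$ and $t\le\theta_{j-1}$. Let $\varsigma_j$ be the supremum of $\|\Upsilon_j(s)-\Upsilon_j(s')\|_1$ over $s,s'\le\theta_j$ with $|s-s'|\le2\delta_j$. By \eqref{hold} and \eqref{Theta}, $\E\varsigma_j\le C(j,s_j)\delta_j^{1/3}$. We require this to be at most $\eta_j$. Then \eqref{g2}, \eqref{err} and \eqref{Aj} give
\begin{equation}\label{wj}
\begin{split}
\|w_j(t)\|_2^2\le C\Big[&\,1_{\{2^{-j}\le t\le2^{2-j}\}}\sup_{2^{-j}\le s<2^{1-j},\,s\le t}\|A_j(s)\|_1+\eta_j1_{\{t\geq2^{-j}\}}\\
&+1_{\{t\geq2^{1-j}\}}\big(\eta_{j-1}N(t)+\varsigma_j+\|\Upsilon_j(t)\|_1\big)\Big].
\end{split}
\end{equation}
The first term is nonzero for at most three values of $j$, and is at most $CN(t)$.

To sum the last term, let $\cM=\sup_{s>0}|e^{s\Delta}\nabla d(t)|$. The maximal theorem gives $\|\cM\|_2\le C\|\nabla d(t)\|_2$. Since $|\Upsilon_j|\le C4^j1_{\{\cM\geq2^{j-1}\}}$, summing a geometric series yields
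\begin{equation}\label{max}
\sum_{j:\,2^{1-j}\le t}\|\Upsilon_j(t)\|_1\le C\int_{\{\cM\geq1/t\}}\cM^2\,\rd x\le CN(t).
\end{equation}
Hence $\sum_j\|w_j(t)\|_2^2\le C(N(t)+\sum_j\varsigma_j)$, and Lemma \ref{energy} applies.
\end{proof}

\section{Convergence of the Ginzburg--Landau approximation}\label{s4}

This section proves Theorem \ref{main}. We mark the objects of Section \ref{s3} with a superscript $k$, stop them at $\theta_k$, and put $w_j^k=z_j^k=0$ for $j>k$.

\subsection*{Compactness}
By Lemma \ref{energy}, $\bP(\theta_l^k\le T)\le C_T/N_l$ for $l\le k$. On $[0,\theta_l^k]$ we have \eqref{hold} and $\cQ^k\le N_l$. On the same interval, $w_j^k$ has a Lipschitz bound in $(x,t)$ that depends only on $j$ and $l$. The fields $z_j^k$ are bounded in $L^\infty_tC^{1/2}_x$, and $\pa_tz_j^k$ is bounded in $L^\infty_tH^{-2}_x$ for each $j$.

The Arzel\`a--Ascoli and Aubin--Lions theorems therefore show that, for every $T$, the laws of
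\[
v^k\ \text{in }C([0,T];H^{-4})\cap L^2(0,T;L^2),\qquad d^k\ \text{in }C([0,T];L^2),
\]
and of $w_j^k,z_j^k$ in $C(\T\times[0,T])$ are tight. We adjoin the Wiener processes and the real variables $\cN_T^k$ for $T\in\mathbb N$.

By Skorokhod's theorem, after passing to a subsequence and to a new probability space, all these variables converge almost surely. Call the limits $v,d,w_j,z_j,W_1,W_2,\cN_T$. The equations and estimates of Section \ref{s3} that we use below are preserved by equality of laws. The increments of the noises are independent of the past of all the variables, and this property passes to the limit. So $W_1,W_2$ are Wiener processes for the augmented filtration generated by $v,d,w_j,z_j,W_1,W_2$.

Almost surely $\cN_T^k$ is bounded in $k$, and so $\theta_k^k>T$ for large $k$. Define
\[
w=\sum_jw_j,\qquad\bar v=v+\sum_jz_j,\qquad u=\bar v+w,\qquad u^{(j)}=v+\sum_{i\le j}(w_i+z_i).
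\]
By \eqref{tiny}, the series converge in $C([0,T];L^q)$, the bound \eqref{wsmall} holds, and almost surely
\begin{equation}\label{uconv}
\hat u^k\to u\quad\text{in }L^2(0,T;L^q).
\end{equation}
Lemma \ref{kin} and Fatou's lemma give $\E\sup_{t\le T}\sum_j\|w_j(t)\|_2^2\le C_T$. By \eqref{err}, for every finite set $\mathcal J$ of indices,
\begin{equation}\label{orth}
\Big\|\sum_{j\in\mathcal J}w_j(t)\Big\|_2^2\le\sum_{j\in\mathcal J}\big(\|w_j(t)\|_2^2+\eta_j1_{\{t\geq2^{-j}\}}\big).
\end{equation}
Hence $\E\sup_{t\le T}\|w\|_2^2<\infty$. By dominated convergence, almost surely,
\begin{equation}\label{ujconv}
u^{(j)}\to u\quad\text{in }L^2(\T\times[0,T])\quad\text{as }j\to\infty .
\end{equation}
The paths of $(u,d)$ are bounded in $L^2\times H^1$ and continuous in $H^{-4}\times L^2$. They are therefore weakly continuous in $L^2\times H^1$.

For the stochastic integrals we use \cite[Lemma 2.1]{DGT}. It states that if the Wiener processes converge uniformly in probability, and the adapted integrands converge in probability in $L^2(0,T;\mathcal L_2)$, then the integrals converge in probability in $L^2(0,T)$. By \eqref{uconv} and Assumption \ref{ass}, this applies to $S(\hat u^k)$ and to $d^k\times\h$.

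\subsection*{The director equation}
Fix a sample point at which the above convergences hold. Since $\int F_\ve(d^k)$ is bounded, $|d|=1$. Let $\tau$ be any weak limit point of $\tau_\ve^k$ in $L^2(\T\times[0,T])$.

Passing to the limit in $d^k\times\tau_\ve^k=\dv(d^k\times\nabla d^k)$ gives
\[
d\times\tau=\dv(d\times\nabla d).
\]
By \eqref{A1},
\[
2d^k\cdot\tau_\ve^k=\pa_t(|d^k|^2-1)+\dv\big(\hat u^k(|d^k|^2-1)\big).
\]
The right side tends to zero in distributions by \eqref{uconv}, so $d\cdot\tau=0$. For smooth $\psi$ and almost every $t$, it follows that
\begin{align*}
\int\tau\cdot\psi=\int(d\times\tau)\cdot(d\times\psi)&=-\sum_i\int(d\times\pa_id)\cdot\pa_i(d\times\psi)\\
&=\int\big(-\nabla d:\nabla\psi+|\nabla d|^2d\cdot\psi\big).
\end{align*}
Thus $\tau=\tau(d)$, and the whole sequence $\tau_\ve^k$ converges weakly.

We can now pass to the limit in the It\^o form of the second equation of \eqref{GL}. This gives \eqref{wd} for almost every $t$, and then for every $t$ by continuity. Lower semicontinuity, Lemma \ref{energy} and the bound on $w$ give Definition \ref{def}(1). With \eqref{tiny} they also give $\E\int_0^T\|\nabla\bar v\|_2^2<\infty$.

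\subsection*{The momentum equation}
By \eqref{L1} and the convergence of $d^k$ in $C([0,T];L^2)$, we have $\nabla d^k\to\nabla d$ in $L^1(\T\times[0,T])$ almost surely. By \eqref{Theta}, for each fixed $j$,
\begin{equation}\label{Tconv}
\Theta_j(\nabla d^k)\to\Theta_j(\nabla d)\quad\text{in }L^1(\T\times[0,T]).
\end{equation}
Fix a smooth divergence-free $\varphi$. For $k\geq j$ put
\begin{align*}
\Xi_j^k(t)={}&\int\big(u^{(j),k}(t)-v^k(0)\big)\cdot\varphi-\int_0^t\langle\varphi,S(\hat u^k)\,\rd W_1^k\rangle\\
&-\int_0^t\!\!\int\Big[\big(u^{(j),k}\otimes u^{(j),k}+\Theta_j(\nabla d^k)\big):\nabla\varphi+u^{(j),k}\cdot\Delta\varphi\Big].
\end{align*}
On the original probability space, \eqref{ujeq} shows that for $t\le\theta_j^k$,
\[
\Xi_j^k(t)=-\int_0^t\!\!\int\big(R+D_j+\Theta_j(\nabla d^k)-\cT_j[\nabla d^k]\big):\nabla\varphi .
\]
The tensor in parentheses equals $R+\Theta_j(\nabla d^k)$ before time $2^{-j}$. It equals $E_j+X_j$ on $\cI_j$. By \eqref{R1} and \eqref{err}, on the event $\{\theta_j^k>T\}$,
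\[
\sup_{t\le T}|\Xi_j^k(t)|\le C_{\varphi,T}\,2^{-j}(1+\cN_T^k).
\]
Lemma \ref{energy} now gives, on either probability space and uniformly in $k\geq j$,
\begin{equation}\label{Xi}
\bP\big(\|\Xi_j^k\|_{L^2(0,T)}>2^{-j/2}\big)\le C2^{-j/2}.
\end{equation}

Let $k\to\infty$ with $j$ fixed. Then $u^{(j),k}\to u^{(j)}$ in $L^2(\T\times[0,T])$ and $v^k(0)\to u_0$. By \eqref{Tconv}, $\Xi_j^k$ converges in probability in $L^2(0,T)$. Its limit $\Xi_j$ is the same expression formed from $u^{(j)}$, $u_0$, $\Theta_j(\nabla d)$ and $S(u)\,\rd W_1$, and it still satisfies \eqref{Xi}.

Now let $j\to\infty$. By dominated convergence, $\Theta_j(\nabla d)\to\nabla d\odot\nabla d$ in $L^1(\T\times[0,T])$. Together with \eqref{ujconv}, this shows that $\Xi_j$ converges almost surely to the difference of the two sides of \eqref{wu}. By \eqref{Xi}, that difference vanishes for almost every $t$, and hence for every $t$ by continuity. Theorem \ref{main} is proved. \qed

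\section{The energy inequality in the deterministic case}\label{s5}

Let $S=0$ and $\h=0$. The construction above is then deterministic, and the expectations may be omitted. We first examine it near $t=0$.

\begin{lemma}\label{local}
The solution of Section \ref{s4} satisfies $w(0)=0$, $w(2^{-l})=0$ for $l\geq1$, and $\|w(t)\|_2\to0$ as $t\to0$. For $0\le t\le1$, with $C=C(\cE_0)$,
\begin{gather}
\cE(\bar v(t),d(t))+\int_0^t\big(\|\nabla\bar v\|_2^2+\|\tau(d)\|_2^2\big)\,\rd s\le\cE_0+Ct^2,\label{loc1}\\
\int_0^t\|\nabla w\|_p^2\,\rd s+\big|\{w\ne0\}\cap(\T\times[0,t])\big|\le Ct^2 .\label{loc2}
\end{gather}
\end{lemma}

\begin{proof}
Each $w_j$ vanishes before time $2^{-j}$ and at all multiples of $\delta_j$. This gives $w(0)=w(2^{-l})=0$.

Only the generations with $2^{-j}\le t$ act before time $t$. For them $\sum\eta_j\le t^2/75$. So \eqref{loc2} follows from \eqref{tiny}. Likewise, \eqref{Qid} and Lemma \ref{work} give
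\[
\cQ^k(t)\le\cE_0+\tfrac{t^2}{75}\Big(2\sup_{s\le t}\cQ^k(s)+4\Big)\qquad\text{for }t\le\min(1,\theta_k^k).
\]
It follows that $\cQ^k\le2\cE_0+1$ on this interval, so that $\theta_0^k>1$, and that $\cQ^k(t)\le\cE_0+Ct^2$. Let $k\to\infty$ and use \eqref{tiny} for the $z_j$. This proves \eqref{loc1}.

It remains to show that $\|w(t)\|_2\to0$. In the rest of the proof, $o(1)$ refers to $t\to0$ and is uniform in $k$. By \eqref{GL}, $(V^k(t),d^k(t))=(u_0,d_0)+o(1)$ in $H^{-3}$. The energy bound upgrades this to strong convergence:
\begin{align*}
&\|V^k(t)-u_0\|_2^2+\|\nabla d^k(t)-\nabla d_0\|_2^2\\
&\quad\le Ct^2-2\langle V^k(t)-u_0,u_0\rangle-2\langle\nabla d^k(t)-\nabla d_0,\nabla d_0\rangle=o(1).
\end{align*}

Let $2^{-j}\le t<2^{1-j}$ with $2\le j\le k$. Then $\sigma(t)\le2t^3$, $s_j\le t$ and $D_{j-1}(t)=0$. Hence $v^k(t)=u_0+o(1)$ and $\nabla d_j^k(t)=\nabla d_0+o(1)$ in $L^2$. By \eqref{R1} and \eqref{Theta}, in $L^1$,
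\[
R(t)=-\nabla d_0\odot\nabla d_0+o(1),\qquad\Theta_j(\nabla d_j^k(t))=\nabla d_0\odot\nabla d_0+o(1).
\]
So $\|A_j(t)\|_1=o(1)$ for these $t$, which controls the first term of \eqref{wj}.

The maximal function $\cM$ in \eqref{max} differs by $o(1)$ in $L^2$ from the maximal function of $\nabla d_0$. Hence the middle expression in \eqref{max} is $o(1)$. The remaining terms of \eqref{wj} sum to $O(t^2)$. Thus $\sum_j\|w_j^k(t)\|_2^2=o(1)$. Letting $k\to\infty$ and using \eqref{orth} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Let $\gamma(t)=\eta(1-e^{-t})$. Call a triple $(u,d,w)$ \emph{admissible on $[0,T]$} if:
\begin{itemize}
\item $(u,d)$ is a weak solution on $[0,T]$ with data $(u_0,d_0)$;
\item $w(T)=0$, and $\|w(t)\|_2\le\eta$ for all $t\le T$;
\item with $\bar v=u-w$, the inequalities \eqref{loc1} and \eqref{loc2} hold on $[0,T]$ with $\gamma(t)$ in place of $Ct^2$.
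\end{itemize}
By Lemma \ref{local}, the solution of Section \ref{s4} is admissible on $[0,2^{-l}]$ for large $l$. It attains its data strongly, by weak continuity, \eqref{loc1} and $\|w(t)\|_2\to0$. Consider all admissible extensions of this triple, ordered by restriction.

None of them is maximal. Indeed, given one on $[0,T]$, apply Lemma \ref{local} to the data $(u(T),d(T))$. Append the resulting solution on $[T,T+2^{-l}]$. Since $C(t-T)^2\le\gamma(t)-\gamma(T)$ for $t$ slightly larger than $T$, the extension is admissible when $l$ is large.

Next consider a chain whose endpoints have a finite supremum $T^*$ that is not attained. Its union is a weak solution on $[0,T^*)$ with bounded energy. By \eqref{wu} and \eqref{wd}, $(u(t),d(t))$ has a weak limit in $\mathbf H\times H^1(\T,\mathbb S^2)$ as $t\uparrow T^*$. Take this limit as the value at $T^*$, and set $w(T^*)=0$. Since $w$ vanishes at the endpoints of the chain, lower semicontinuity along these endpoints gives the energy inequality at $T^*$. So the chain has an upper bound.

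By Zorn's lemma, there must be a chain with unbounded endpoints. Its union is the required solution.
\end{proof}

\appendix
\section{It\^o's formula for the weighted energy}\label{app}

Let $d\in C_tH^1\cap L^2_tH^2$ solve the second equation of \eqref{GL}. In It\^o form,
\[
\rd d=\big(\tau_\ve-\hat u\cdot\nabla d+\tfrac12(d\times\h)\times\h\big)\rd t+(d\times\h)\,\rd W_2 .
\]
Since $d\cdot(d\times\h)=0$ and $d\cdot((d\times\h)\times\h)=-|d\times\h|^2$, the noise drops out of the equation for $|d|^2$:
\begin{equation}\label{A1}
\pa_t|d|^2+\hat u\cdot\nabla|d|^2=2d\cdot\tau_\ve=\Delta|d|^2-2|\nabla d|^2+2\ve^{-2}(1-|d|^2)|d|^2 .
\end{equation}
Testing with $(|d|^2-1)_+$ gives $|d|\le1$. Equation \eqref{A1} also shows that the noise does not contribute to $\rd F_\ve(d)$.

Let $\phi\geq0$ be Lipschitz and independent of time. Write $\hat u=a+b$, where $a\in L^2_tW^{1,\infty}$ is divergence free and $b\in L^2_tL^\infty$. The derivative of $\int\phi e_\ve$ in a direction $f$ is
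\[
-\int f\cdot(\phi\tau_\ve+\nabla\phi\cdot\nabla d).
\]
We have $\tau_\ve\cdot\nabla d=\dv(\nabla d\odot\nabla d)-\nabla e_\ve$. So for $f=-a\cdot\nabla d$, integration by parts turns this derivative into
\[
\int\big(e_\ve\,a\cdot\nabla\phi-\phi\,\nabla a:\nabla d\odot\nabla d\big).
\]
It\^o's formula, applied to a spatial mollification of $d$ and followed by a passage to the limit, gives
\begin{equation}\label{A2}
\begin{split}
\rd\int\phi e_\ve={}&\Big[\int\big(e_\ve\,a\cdot\nabla\phi-\phi\,\nabla a:\nabla d\odot\nabla d\big)\\
&\quad-\int(\tau_\ve-b\cdot\nabla d)\cdot(\phi\tau_\ve+\nabla\phi\cdot\nabla d)+I_\phi\Big]\rd t\\
&+\Big[\int\phi\,\nabla d:(d\times\nabla\h)\Big]\rd W_2 .
\end{split}
\end{equation}
Here
\[
I_\phi=\frac12\int\phi\Big(\nabla d:\nabla\big((d\times\h)\times\h\big)+|\nabla(d\times\h)|^2\Big),
\]
so that $|I_\phi|\le C\|\h\|_{C^1}^2\int\phi(1+e_\ve)$.

Suppose that $|\nabla\phi|\le\phi/\rho$. By Young's inequality,
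\[
-(\tau_\ve-b\cdot\nabla d)\cdot(\phi\tau_\ve+\nabla\phi\cdot\nabla d)\le\phi\,(\rho^{-2}+|b|^2)|\nabla d|^2 .
\]
The drift in \eqref{A2} is then at most
\begin{equation}\label{A3}
\int\phi e_\ve\big(\rho^{-1}|a|+2|\nabla a|+2\rho^{-2}+2|b|^2+C\big)+C\int\phi .
\end{equation}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BHP} A. de Bouard, A. Hocquet, and A. Prohl, \emph{Existence, uniqueness and regularity for the stochastic Ericksen--Leslie equation}, arXiv:1902.05921.

\bibitem{BN} F. Brandt and V. Nguyen, \emph{Existence of global weak solutions for a simplified Ericksen--Leslie fluid interacting with a rigid body}, arXiv:2611.20677.

\bibitem{BFH} D. Breit, E. Feireisl, and M. Hofmanov\'a, \emph{Solution semiflow to the isentropic Euler system}, Arch. Ration. Mech. Anal. \textbf{235} (2020), 167--194.

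\bibitem{BCL} H. Brezis, J.-M. Coron, and E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. \textbf{107} (1986), 649--705.

\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BHR} Z. Brze\'zniak, E. Hausenblas, and P. A. Razafimandimby, \emph{Some results on the penalised nematic liquid crystals driven by multiplicative noise: weak solution and maximum principle}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{7} (2019), 417--475.

\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019), 101--144.

\bibitem{CLT} Y. Cao, E. Lunasin, and E. Titi, \emph{Global well-posedness of the three-dimensional viscous and inviscid simplified Bardina turbulence models}, Commun. Math. Sci. \textbf{4} (2006), 823--848.

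\bibitem{Ch} Y. Chen, \emph{The weak solutions to the evolution problems of harmonic maps}, Math. Z. \textbf{201} (1989), 69--74.

\bibitem{CL} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. \textbf{229} (2022), 987--1054.

\bibitem{DaS} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.

\bibitem{DGT} A. Debussche, N. Glatt-Holtz, and R. Temam, \emph{Local martingale and pathwise solutions for an abstract fluids model}, Phys. D \textbf{240} (2011), 1123--1144.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009), 1417--1436.

\bibitem{DLL} W. Ding, J. Li, and W. Li, \emph{Nonstationary weak limit of a stationary harmonic map sequence}, Comm. Pure Appl. Math. \textbf{56} (2003), 270--277.

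\bibitem{DHW} H. Du, T. Huang, and C. Wang, \emph{Weak compactness of simplified nematic liquid flows in 2D}, arXiv:2006.04210.

\bibitem{DW} H. Du and C. Wang, \emph{Global weak solutions to the stochastic Ericksen--Leslie equations in dimension two}, arXiv preprint, November 2020.

\bibitem{Er} J. L. Ericksen, \emph{Hydrostatic theory of liquid crystals}, Arch. Ration. Mech. Anal. \textbf{9} (1962), 371--378.

\bibitem{FGHHW} Z. Feng, J. F. Grotowski, M.-C. Hong, C. van der Heide, and J. Wu, \emph{Existence of strong solutions of the stochastic Ericksen--Leslie system with general Frank constants}, arXiv:2612.04344.

\bibitem{HZZ} M. Hofmanov\'a, R. Zhu, and X. Zhu, \emph{Global-in-time probabilistically strong and Markov solutions to stochastic 3D Navier--Stokes equations: existence and nonuniqueness}, Ann. Probab. \textbf{51} (2023), 524--579.

\bibitem{Ho} M.-C. Hong, \emph{Global existence of solutions of the simplified Ericksen--Leslie system in dimension two}, Calc. Var. Partial Differential Equations \textbf{40} (2011), 15--36.

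\bibitem{HLLW} T. Huang, F.-H. Lin, C. Liu, and C. Wang, \emph{Finite time singularity of the nematic liquid crystal flows in dimension three}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1223--1254.

\bibitem{Ko} J. Kortum, \emph{Concentration-cancellation in the Ericksen--Leslie model}, Calc. Var. Partial Differential Equations \textbf{59} (2020), no.~6.

\bibitem{KW} J. Kortum and C. Wang, \emph{Existence and compactness of global weak solutions of three-dimensional axisymmetric Ericksen--Leslie system}, arXiv:2403.18559.

\bibitem{La} R. Lasarzik, \emph{Measure-valued solutions to the Ericksen--Leslie model equipped with the Oseen--Frank energy}, arXiv:1711.04638.

\bibitem{LR} R. Lasarzik and M. E. V. Reiter, \emph{Analysis and numerical approximation of energy-variational solutions to the Ericksen--Leslie equations}, arXiv:2210.17242.

\bibitem{Le} F. M. Leslie, \emph{Some constitutive equations for liquid crystals}, Arch. Ration. Mech. Anal. \textbf{28} (1968), 265--283.

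\bibitem{LLW} F.-H. Lin, J. Lin, and C. Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 297--336.

\bibitem{LL} F.-H. Lin and C. Liu, \emph{Nonparabolic dissipative systems modeling the flow of liquid crystals}, Comm. Pure Appl. Math. \textbf{48} (1995), 501--537.

\bibitem{LW} F.-H. Lin and C. Wang, \emph{Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math. \textbf{69} (2016), 1532--1571.

\bibitem{LiR} W. Liu and M. R\"ockner, \emph{Stochastic partial differential equations: an introduction}, Springer, 2015.

\bibitem{NW} Q.-H. Nguyen and Z. Wang, \emph{Flexibility for the three-dimensional Navier--Stokes equations via moving Hill vortices}, arXiv:2608.20068.

\bibitem{Wi} E. Wiedemann, \emph{Existence of weak solutions for the incompressible Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 727--730.

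\end{thebibliography}
\end{document}
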